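\documentclass[twoside,10pt]{amsart}

\usepackage{amsthm,amsmath,amsfonts,amssymb}
\usepackage[T1]{fontenc}
\usepackage[all]{xy}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{quest}{Question}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\def\A{\mathbb{A}}
\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\P{\mathbb{P}}
\def\O{\mathcal O}
\def\B{\mathcal B}
\def\E{\mathcal E}
\def\K{\mathcal K}
\def\L{\mathcal L}
\def\V{\mathcal V}
\def\Y{\mathcal Y}
\def\tor{\mathrm{tor}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}

\title{Rigidity of projective modules over smooth affine varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

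\begin{document}

\begin{abstract}
On a smooth affine variety of any dimension over an algebraically closed field of characteristic $0$, the vector bundles of given rank and Chern classes form a countable set. This set is unchanged by algebraically closed extensions of the field and, up to bijection, by algebraic equivalence of the Chern classes. In particular, stably free modules have no moduli. We also show that a principal open subset of $\C^4$ can carry infinitely many of them.
\end{abstract}

\maketitle

\section{Introduction}

Let $R$ be a smooth algebra of dimension $d$ over an algebraically closed field $k$, and put $X=\Spec R$. Two finitely generated projective $R$-modules are \emph{stably isomorphic} if they become isomorphic once the same free module is added to both. A module is \emph{cancellative} if it is alone in its stable class. This always happens in rank $r>d$ (\cite{Bass}), and also in rank $d$ by a theorem of Suslin (\cite{Suslin77}). It can fail in rank $d-2$, as Mohan Kumar showed by constructing stably free modules which are not free (\cite{MK}).

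The intermediate rank $d-1$ was reached by Fasel, who proved that stably free modules over smooth affine threefolds are free in characteristic different from $2$ and $3$ (\cite{Fasel11}). Fasel, Rao and Swan extended this to stably free modules of rank $d-1$ in any dimension (\cite{FRS}), and Asok and Fasel showed that bundles of rank $2$ on threefolds are classified by their Chern classes (\cite{AF}). In characteristic $0$, it is now known that every module of rank $d-1$ is cancellative (\cite{Fasel21}), and that it splits off a free summand when its top Chern class vanishes (\cite{ABH}). Real versions are studied in \cite{BFL}.

In the ranks $r\leq d-2$, where cancellation does fail, much less is understood. There are examples (\cite{MK}; \cite{Wendt}), criteria in dimension $4$ (\cite{Syed}), and a description of the rational homotopy type of the classifying space (\cite{AFH}). An integral computation would need $\A^1$-homotopy sheaves of $GL_r$ which are known in very few degrees. We are not aware of any general result on the following basic problem.

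\begin{quest}
How large can a stable class of projective modules be? Can non-isomorphic stably free modules vary in a continuous family?
\end{quest}

Over $\C$ the Chow groups of $X$ are often uncountable, so projective modules do have moduli. We prove that the Chern classes account for all of them, whatever the rank and the dimension. For $c=(c_1,\ldots,c_r)\in\prod_{i=1}^rCH^i(X)$, let $\V_r(X,c)$ be the set of isomorphism classes of vector bundles of rank $r$ on $X$ with Chern classes $c$. Our main result is the following (Theorems \ref{basechange}, \ref{nomoduli} and \ref{deformation}).

\begin{thmA}
Let $X$ be a smooth affine variety over an algebraically closed field $k$ of characteristic $0$, let $r\geq 1$ and let $c\in\prod_{i=1}^rCH^i(X)$.
\begin{enumerate}
\item The set $\V_r(X,c)$ is countable.
\item The map $\V_r(X,c)\to\V_r(X_L,c)$ is bijective for every algebraically closed extension $L$ of $k$.
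\item If $k$ is uncountable, all the members of a connected algebraic family of bundles in $\V_r(X,c)$ are isomorphic.
\item If $c'$ is algebraically equivalent to $c$, there is a bijection $\V_r(X,c)\simeq\V_r(X,c')$.
\end{enumerate}
\end{thmA}

The case $c=0$ contains the stably free modules. Thus a smooth complex affine variety has only countably many of them, and they are all defined over $\overline\Q$ if the variety is. Part (4) has consequences for the classical existence and cancellation problems. Any $r$ algebraically trivial cycles of codimensions $1,\ldots,r$ are the Chern classes of a bundle of rank $r$ (Corollary \ref{existence}); for earlier existence theorems, on threefolds and for zero-cycles, see \cite{MKM} and \cite{Murthy}. Moreover the number of modules in a stable class is a deformation invariant, and hence so is the property of being cancellative (Corollary \ref{cancel}).

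On a threefold, $\V_r(X,c)$ has at most one element. One dimension higher, the bound in (1) is already attained, on varieties as simple as one could wish (Theorem \ref{infinite}).

\begin{thmB}
There is a polynomial $f$ such that $\C[x_1,x_2,x_3,x_4,1/f]$ has infinitely many pairwise non-isomorphic stably free modules of rank $2$.
\end{thmB}

The proof of Theorem A computes no homotopy sheaf. In Section \ref{rigid} we prove a rigidity theorem, in the sense of Suslin (\cite{Suslin83}) and Gabber (\cite{Gabber}), for the torsion part of an unstable motivic space. It is deduced from the known theorem for spectra (\cite{RO}; \cite{AD}) by means of the $\P^1$-Freudenthal theorem of Asok, Bachmann and Hopkins (\cite{ABH}). Rigidity of unstable homotopy sheaves was first considered by Morel (\cite{MorelFM}), and the idea of using \cite{ABH} to carry a rigidity theorem from spectra to spaces appears, for the \'etale topology, in work of Mattis (\cite{Mattis}). In Section \ref{fibre} we apply the result to the fibre of the map given by the Chern classes, which is torsion by \cite{AFH}. Chern classes which move along a curve are locally trivial on $X$, and this lets us transport bundles from one point of the curve to any other. Section \ref{rows} proves Theorem B, starting from Totaro's threefolds with infinite Chow groups modulo $2$ (\cite{Totaro}). Theorem A and its corollaries are proved in Section \ref{main}.

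\subsection{Notations and conventions}
The field $k$ is algebraically closed of characteristic $0$. The letter $X$ denotes a smooth connected affine $k$-variety, and a \emph{curve} is such a variety of dimension $1$. Finite sets count as countable. Two cycle classes, or two vector bundles, on $X$ are \emph{algebraically equivalent} if they are joined by a finite chain of families parametrized by curves.

A \emph{motivic space} is an $\A^1$-invariant Nisnevich sheaf of spaces on smooth $k$-schemes. Fibres and colimits are meant in the homotopical sense, and connectivity refers to homotopy sheaves. We use two standard facts: equivalences are detected on henselian local rings, and if $\Y$ is $n$-connected then the space of sections $\Y(U)$ is $(n-\dim U)$-connected. We write $\Sigma^\infty$ and $\Omega^\infty$ for stabilization with respect to $\P^1$.

If $B$ is a filtered colimit of smooth $k$-algebras $B_\alpha$, we put $U_B=U\times\Spec B$ and $\Y(U_B)=\operatorname{colim}\Y(U\times\Spec B_\alpha)$, and similarly for Chow groups. The presheaf $U\mapsto\Y(U_B)$ is again a motivic space.

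\section{Rigid motivic spaces}\label{rigid}

\begin{defin}
A \emph{test algebra} is either $k$, or the henselization $O$ of the local ring of a curve at a closed point, or an algebraically closed field $K$ of transcendence degree $1$ over $k$. A motivic space $\Y$ is \emph{rigid} if $\Y(U)\to\Y(U_B)$ is an equivalence for every smooth $U$ and every test algebra $B$.
\end{defin}

If $\Y$ is rigid, then any $k$-homomorphism $B\to B'$ of test algebras induces an equivalence $\Y(U_B)\to\Y(U_{B'})$. Rigid spaces are closed under finite limits and filtered colimits.

\subsection{The stable case}
The theorem of Ananyevskiy and Druzhinin (\cite{AD}) includes the following statement. If a motivic spectrum $E$ over $k$ is annihilated by a positive integer, then restriction to the closed point induces isomorphisms $E^{p,q}(O)\to E^{p,q}(k)$ for every $O$ as above.

\begin{lem}\label{stable}
For any motivic spectrum $E$ and any $m\geq 1$, the space $\Omega^\infty(E/m)$ is rigid.
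\end{lem}

\begin{proof}
Fix $U$ and $n\geq 0$, and put $G(B)=\pi_n(\Omega^\infty(E/m)(U_B))$. This functor is represented by the function spectrum $\underline{\mathrm{Hom}}(\Sigma^\infty U_+,E/m)$, which is annihilated by $m^2$. Hence $G(k)\to G(O)$ is bijective.

The case of $K$ follows by Suslin's argument. The field $K$ is the filtered union of the coordinate rings $k[C]\subset K$ of curves. Each curve has a rational point, so $G(k)\to G(K)$ is injective. Each inclusion $k[C]\subset K$ extends to the henselization of $C$ at a closed point, so $G(k)\to G(K)$ is surjective.
\end{proof}

A pointed simply connected motivic space $\Y$ has a functorial rationalization $\Y\to\Y_\Q$ (\cite[\S 4]{AFH}). Its target is a simply connected motivic space with homotopy sheaves $\pi_i(\Y)\otimes\Q$. We denote by $\Y^{\tor}$ the fibre of $\Y\to\Y_\Q$. If $\Y$ is $n$-connected, then $\Y^{\tor}$ is $(n-1)$-connected. By the five lemma, rationalization takes a fibre sequence of simply connected spaces to a fibre sequence. The same is then true of $\Y\mapsto\Y^{\tor}$.

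\begin{cor}\label{stabletor}
Let $E$ be a motivic spectrum such that $\Omega^\infty E$ is simply connected. Then $(\Omega^\infty E)^{\tor}$ is rigid.
\end{cor}

\begin{proof}
The rationalization of $\Omega^\infty E$ is $\Omega^\infty(E\otimes\Q)$. Therefore $(\Omega^\infty E)^{\tor}$ is the filtered colimit of the spaces $\Omega^\infty(\Sigma^{-1}E/m)$.
\end{proof}

\subsection{The unstable case}
Let $S^{p,q}=S^{p-q}\wedge\mathbb G_m^{\wedge q}$. Following \cite{ABH}, let $O(S^{p,q})$ be the class of \emph{weakly $S^{p,q}$-cellular} spaces. It is the smallest class of pointed motivic spaces which contains $S^{p,q}\wedge U_+$ for all smooth $U$, and which is closed under colimits and under extensions in cofibre sequences. Its members are $(p-q-1)$-connected. It contains $S^{p,q}\wedge\Y$ for any pointed $\Y$, since $\Y$ is a colimit of spaces $U_+$. We need the following form of the $\P^1$-Freudenthal theorem, valid in characteristic $0$.

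\begin{thm}[{\cite[\S 6]{ABH}}]\label{freudenthal}
Let $\Y\in O(S^{p,q})$ with $p-q\geq 2$ and $q\geq 2$. Then the fibre of $\Y\to\Omega^\infty\Sigma^\infty\Y$ belongs to $O(S^{a,2q})$, where $a=\min(2p-1,\,p+2q-1)$.
\end{thm}

\begin{thm}\label{unstable}
If $\Y\in O(S^{4,2})$, then $\Y^{\tor}$ is rigid.
\end{thm}

\begin{proof}
Put $\Y_0=\Y$, and let $\Y_{n+1}$ be the fibre of $\Y_n\to\Omega^\infty\Sigma^\infty\Y_n$. Under the hypotheses of Theorem \ref{freudenthal} we have
$$a-2q=\min\bigl(2(p-q)-1,\;p-1\bigr)\geq p-q+1.$$
By induction, $\Y_n\in O(S^{p,q})$ for some $p,q$ with $q\geq 2$ and $p-q\geq n+2$. In particular $\Y_n$ is $(n+1)$-connected, and $\Y_n^{\tor}$ is $n$-connected. The space $\Omega^\infty\Sigma^\infty\Y_n$ is simply connected by Morel's stable connectivity theorem (\cite{MorelConn}). We thus have fibre sequences
$$\Y_{n+1}^{\tor}\longrightarrow\Y_n^{\tor}\longrightarrow\mathcal W_n,\qquad \mathcal W_n=(\Omega^\infty\Sigma^\infty\Y_n)^{\tor},$$
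in which $\mathcal W_n$ is connected, and is rigid by Corollary \ref{stabletor}.

Fix a test algebra $B$ and a henselian local ring $A$ of a smooth variety of dimension $e$. For a motivic space $\mathcal Z$, let $\mathcal Z(A)$ and $\mathcal Z(A_B)$ be the stalks at $A$ of $\mathcal Z$ and of $U\mapsto\mathcal Z(U_B)$. We obtain a map of fibre sequences of ordinary spaces
$$\xymatrix{\Y_{n+1}^{\tor}(A)\ar[r]\ar[d]_-{\rho_{n+1}} & \Y_n^{\tor}(A)\ar[r]\ar[d]_-{\rho_n} & \mathcal W_n(A)\ar[d]^-{\simeq}\\
\Y_{n+1}^{\tor}(A_B)\ar[r] & \Y_n^{\tor}(A_B)\ar[r] & \mathcal W_n(A_B).}$$
The left square is cartesian. Its lower arrow is surjective on $\pi_0$, because $\mathcal W_n(A_B)\simeq\mathcal W_n(A)$ is connected. So every fibre of $\rho_n$ is a fibre of $\rho_{n+1}$, and consequently every fibre of $\rho_0$ is a fibre of $\rho_n$ for all $n$.

Now $\Spec A\times\Spec B$ is a limit of smooth schemes of dimension at most $e+1$. Hence the source and the target of $\rho_n$ are $(n-e-1)$-connected. Letting $n$ grow, we see that all the fibres of $\rho_0$ are contractible. This holds for every $A$, so $\Y^{\tor}$ is rigid.
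\end{proof}

\section{The fibre of the Chern classes}\label{fibre}

Let $\B_r$ be the motivic space associated with $BGL_r$. For $U$ smooth and affine, $\pi_0(\B_r(U))$ is the set $\V_r(U)$ of isomorphism classes of bundles of rank $r$ (\cite{Morel}; \cite{Schlichting}; \cite[Theorem 1]{AHW1}). The universal Chern classes define a pointed map
$$\B_r\longrightarrow\K_r:=\prod_{i=1}^rK(\Z(i),2i),$$
whose fibre we denote by $\Phi_r$. Put
$$C_r(U)=\prod_{i=1}^rCH^i(U),\qquad \Pi_r(U)=\prod_{i=1}^rH^{2i-1}(U,\Z(i)).$$
Then $\pi_0(\K_r(U))=C_r(U)$. Since $\K_r$ is an infinite loop space, the fundamental group of $\K_r(U)$ at any base point is canonically $\Pi_r(U)$. All of this passes to the schemes $X_B$ by taking colimits.

\subsection{Rigidity of $\Phi_r$}

\begin{lem}\label{cellular}
The motivic space $BSL_r$ belongs to $O(S^{4,2})$.
\end{lem}

\begin{proof}
The space $BSL_1$ is a point. For $j\geq 2$, the homotopy orbits of $SL_j$ acting on $\A^j\setminus 0$ and on $\A^j$ are $BSL_{j-1}$ and $BSL_j$. The cofibre of $BSL_{j-1}\to BSL_j$ is therefore the colimit of a simplicial object whose terms are $S^{2j,j}\wedge(SL_j^{\,n})_+$. These terms lie in $O(S^{4,2})$, and we conclude by induction on $j$.
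\end{proof}

\begin{prop}\label{phi}
The space $\Phi_r$ is rigid.
\end{prop}

\begin{proof}
The first Chern class is the determinant $\B_r\to B\mathbb G_m=K(\Z(1),2)$, whose fibre is $BSL_r$. Hence $\Phi_r$ is also the fibre of the map of simply connected spaces
$$BSL_r\longrightarrow\K_r':=\prod_{i=2}^rK(\Z(i),2i).$$
This map is a rational equivalence by \cite[\S 5]{AFH}. Let us recall why. Comparing $BSL_{j-1}\to BSL_j$ with $\K'_{j-1}\to\K'_j$, the induced map on fibres is, up to sign, the fundamental class $\A^j\setminus 0\to K(\Z(j),2j-1)$. It is shown in \emph{loc.\ cit.} that the latter is a rational equivalence as soon as $-1$ is a sum of squares in the base field.

It follows that $\Phi_r$ is the fibre of $(BSL_r)^{\tor}\to(\K'_r)^{\tor}$. The source is rigid by Lemma \ref{cellular} and Theorem \ref{unstable}. The target is rigid by Corollary \ref{stabletor}.
\end{proof}

\subsection{Spaces of lifts}
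Let $B$ be a smooth algebra or a test algebra, and let $\gamma$ be a point of $\K_r(X_B)$. We write $(\gamma_1,\ldots,\gamma_r)$ for its class in $C_r(X_B)$. Let $\L(\gamma)$ be the fibre of $\B_r(X_B)\to\K_r(X_B)$ over $\gamma$. The exact sequence of this fibration gives
\begin{equation}\label{orbits}
\V_r(X_B,\gamma)=\pi_0(\L(\gamma))/\Pi_r(X_B).
\end{equation}
We say that $\gamma$ has \emph{constant determinant} if $\gamma_1$ is pulled back from $\Pic X$.

\begin{lem}\label{local}
Let $B$ be a test algebra and let $\gamma\in C_r(X_B)$ have constant determinant. Then $X$ has a finite open cover by subsets $U$ such that $\gamma$ vanishes in $C_r(U_B)$.
\end{lem}

\begin{proof}
This is clear for $\gamma_1$. For $i\geq 2$, the class $\gamma_i$ comes from $CH^i(X\times C)$, where $C$ is a curve or a point. The functor $U\mapsto CH^i(U\times C)$ is a homotopy invariant presheaf with transfers. Its value on a field $F$ is $CH^i(C_F)$, which is zero for reasons of dimension. By Voevodsky's theorem (\cite[Lecture 11]{MVW}), its Zariski sheafification is zero.
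\end{proof}

\begin{prop}\label{lifts}
Let $B\to B'$ be a $k$-homomorphism of test algebras. Let $\gamma\in\K_r(X_B)$ have constant determinant, and let $\gamma'$ be its image in $\K_r(X_{B'})$. Then $\L(\gamma)\to\L(\gamma')$ is an equivalence. In particular, the map $\V_r(X_B,\gamma)\to\V_r(X_{B'},\gamma')$ is surjective.
\end{prop}

\begin{proof}
Let $U$ range over the open subsets of $X$. The maps $\L(\gamma|_U)\to\L(\gamma'|_U)$ form a morphism of Zariski sheaves of spaces. Suppose that $\gamma$ vanishes in $C_r(U_B)$. A path from $\gamma|_U$ to the base point then identifies this map with $\Phi_r(U_B)\to\Phi_r(U_{B'})$, which is an equivalence by Proposition \ref{phi}. This applies to the members of the cover given by Lemma \ref{local} and to all their intersections. By descent, the map on global sections is an equivalence. The last assertion follows from \eqref{orbits}.
\end{proof}

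\subsection{Transport along a curve}
Let $C$ be a curve and let $K$ be an algebraic closure of $k(C)$. For $t\in C(k)$, let $O_t$ be the henselization of $C$ at $t$, and fix an embedding $O_t\to K$ over $k[C]$. From now on, a subscript $t$, $O_t$ or $K$ denotes the corresponding restriction of an object on $X\times C$.

\begin{prop}\label{transport}
Let $\gamma\in\K_r(X\times C)$ have constant determinant, and let $s,t\in C(k)$. There is a bijection
$$\tau_\gamma:\V_r(X,\gamma_s)\longrightarrow\V_r(X,\gamma_t)$$
with the following properties.
\begin{enumerate}
\item If $\E$ is a bundle of rank $r$ on $X\times C$ with Chern classes $\gamma$, then $\tau_\gamma(\E_s)=\E_t$.
\item For $n\geq 0$ we have $\tau_{(\gamma,0)}(E\oplus\O_X^n)=\tau_\gamma(E)\oplus\O_X^n$, where $(\gamma,0)$ is the image of $\gamma$ in $\K_{r+n}(X\times C)$.
\end{enumerate}
\end{prop}

\begin{proof}
Apply Proposition \ref{lifts} to the residue maps of $O_s$ and $O_t$, and to their embeddings in $K$. We obtain equivalences
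$$\L(\gamma_s)\longleftarrow\L(\gamma_{O_s})\longrightarrow\L(\gamma_K)\longleftarrow\L(\gamma_{O_t})\longrightarrow\L(\gamma_t).$$
The group $\Pi_r(X)$ acts by pull-back on the sets of components of these five spaces, and the four maps are equivariant. So we get a $\Pi_r(X)$-equivariant bijection $\pi_0(\L(\gamma_s))\simeq\pi_0(\L(\gamma_t))$. By \eqref{orbits}, it induces a bijection $\tau_\gamma$ on orbits.

A bundle $\E$ as in (1) comes from a point of $\L(\gamma)$. The restrictions of this point to the five spaces correspond to each other, which proves (1). For (2), fix a homotopy between the composites $\B_r\to\B_{r+n}\to\K_{r+n}$ and $\B_r\to\K_r\to\K_{r+n}$. It yields maps $\L(\gamma)\to\L((\gamma,0))$ which commute with all the restrictions above.
\end{proof}

The condition on the determinant can be arranged by twisting.

\begin{lem}\label{kummer}
Let $M$ be a line bundle on $X\times C$, let $s\in C(k)$, and let $r\geq 1$. There are a connected finite \'etale cover $C'\to C$ and a line bundle $N$ on $X\times C'$ such that $M\otimes N^{-r}$ is pulled back from $X$.
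\end{lem}

\begin{proof}
Let $M_0$ be the pull-back of $M_s$ to $X\times C$. The class of $M\otimes M_0^{-1}$ in $H^2_{et}(X\times C,\mu_r)$ vanishes on $X\times\{s\}$. Since $C$ is an affine curve, the K\"unneth formula shows that this class lies in the summand $H^1_{et}(X,\mu_r)\otimes H^1_{et}(C,\Z/r)$. The group $H^1_{et}(C,\Z/r)$ is finite, so it is killed by a connected finite \'etale cover $C'$. By the Kummer sequence, $M\otimes M_0^{-1}$ becomes an $r$-th power on $X\times C'$.
\end{proof}

\section{Unimodular rows in four variables}\label{rows}

Let $f\in k[x_1,\ldots,x_4]$ be non-constant, with zero locus $D\subset\A^4$. Put $U=\A^4\setminus D$ and $R=k[U]$. The localization sequence for higher Chow groups gives $CH^j(U)=0$ for $j>0$, together with isomorphisms
\begin{equation}\label{loc}
H^3(U,\Z(2))\simeq CH_2(D),\qquad H^5(U,\Z(3))\simeq CH_1(D).
\end{equation}
In particular $H^5(U,\Z/2(3))=CH_1(D)/2$. Consider the group
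$$G(U)=H^5(U,\Z/2(3))\big/Sq^2H^3(U,\Z(2)).$$

A unimodular row $v\in Um_3(R)$ is a morphism from $U$ to $W=\A^3\setminus 0$. We put $[v]=v^*\xi$, where $\xi\in H^5(W,\Z(3))$ is the fundamental class. Recall that the kernels of two rows are isomorphic if and only if the rows lie in the same orbit of $GL_3(R)$.

\begin{lem}\label{invariant}
The image of $[v]$ in $G(U)$ depends only on the $GL_3(R)$-orbit of $v$.
\end{lem}

\begin{proof}
The motive of $W$ is $\Z\oplus\Z(3)[5]$, so that
$$H^5(W\times GL_3,\Z(3))=H^5(GL_3,\Z(3))\oplus\Z\xi.$$
Pull $\xi$ back along the action $W\times GL_3\to W$, and restrict to $W\times\{1\}$ and to $\{e_1\}\times GL_3$. This shows that $[vg]=[v]+[e_1g]$ for every $g\in GL_3(R)$.

The row $e_1g$ is also the first row of some $g'\in SL_3(R)$. So $[e_1g]$ is pulled back along $g':U\to SL_3$. The group $H^5(SL_3,\Z/2(3))=\Z/2$ is generated by $Sq^2$ of the generator of $H^3(SL_3,\Z(2))$ (\cite{Williams}); this is the Wu formula $Sq^2c_2=c_3$ on $BSL_3$, after looping. Hence $[e_1g]$ vanishes in $G(U)$.
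\end{proof}

\begin{lem}\label{realize}
Every element of $H^5(U,\Z(3))$ is of the form $[v]$.
\end{lem}

\begin{proof}
We have $H^5(U,\Z(3))=H^2(U,\mathbf K_3^M)$. The motivic space $W$ is simply connected, with $\pi_2(W)=\mathbf K^{MW}_3$ (\cite{Morel}). The class $\xi$ is the image of the tautological class in $H^2(W,\mathbf K_3^{MW})$.

We first lift to $H^2(U,\mathbf K_3^{MW})$, arguing as in \cite{Fasel11}. The obstruction lies in $H^3(U,\mathbf I^4)$. Fields of transcendence degree at most $4$ over $k$ have $I^5=0$ and cohomological dimension at most $4$. By \cite{OVV}, the sheaf $\mathbf I^4$ therefore agrees on $U$ with the sheaf $\mathcal H^4$ of \'etale cohomology modulo $2$. The Bloch--Ogus spectral sequence (\cite{BO}) gives $H^3(U,\mathcal H^4)=H^7_{et}(U,\Z/2)$, which vanishes because $U$ is an affine fourfold.

We next lift through the Postnikov tower of $W$. The only possible obstruction lies in $H^4(U,\pi_3(W))$. The Rost--Schmid complex (\cite[Chapter 5]{Morel}) shows that this group is a quotient of $H^4(\A^4,\pi_3(W))$, which is zero by strict $\A^1$-invariance. Finally, since $U$ is affine, every map of motivic spaces $U\to W$ is represented by a morphism of schemes (\cite[\S 4.2]{AHW2}).
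\end{proof}

\begin{thm}\label{infinite}
There is an irreducible $f\in\C[x_1,\ldots,x_4]$ such that the ring $\C[x_1,\ldots,x_4,1/f]$ has infinitely many pairwise non-isomorphic stably free modules of rank $2$.
\end{thm}

\begin{proof}
First note that $CH_{n-1}(V)/2$ is finite for any complex algebraic set $V$ of dimension at most $n$. For $V$ smooth and projective, this holds because the N\'eron--Severi group is finitely generated and $\Pic^0$ is divisible. The general case follows by resolution of singularities and the localization sequence.

By \cite{Totaro}, a very general principally polarized complex abelian threefold $A$ has infinite $CH_1(A)/2$. Choose a hypersurface $D=\{f=0\}\subset\A^4$ birational to $A$, and let $V$ be a common dense open subset. The group $CH_1(A\setminus V)/2$ is finite, so $CH_1(V)/2$ is infinite. The latter is a quotient of $CH_1(D)/2$, which is therefore infinite too. On the other hand $CH_2(D)/2$ is finite. In view of \eqref{loc}, the group $G(U)$ is infinite. By Lemmas \ref{invariant} and \ref{realize}, the set $Um_3(R)/GL_3(R)$ surjects onto it.
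\end{proof}

\section{Main results}\label{main}

\subsection{Countability and absence of moduli}

\begin{thm}\label{basechange}
Let $c\in C_r(X)$. For every algebraically closed extension $L$ of $k$, the map $\V_r(X,c)\to\V_r(X_L,c)$ is bijective. The set $\V_r(X,c)$ is countable.
\end{thm}

\begin{proof}
An isomorphism over $L$ between two bundles defined over $k$ exists over a finitely generated $k$-subalgebra of $L$. It can be specialized at a $k$-point, so the map is injective.

A bundle on $X_L$ with Chern classes $c$ descends, together with the equalities of its Chern classes, to an algebraically closed subfield of finite transcendence degree over $k$. Our results hold over every algebraically closed field of characteristic $0$. By induction on the transcendence degree, we may thus assume that $L$ is a test algebra. Surjectivity is then Proposition \ref{lifts} for the map $k\to L$.

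Finally, $X$ and $c$ come from a variety $X_0$ and a class $c_0$ over a countable algebraically closed subfield of $k$. A countable ring has only countably many finitely generated projective modules up to isomorphism. We have just seen that $\V_r(X_0,c_0)\to\V_r(X,c)$ is bijective.
\end{proof}

\begin{cor}\label{stablyfree}
There are only countably many isomorphism classes of stably free modules over $k[X]$. Extension of scalars identifies them with the isomorphism classes of stably free modules over $L[X]$, for any algebraically closed $L\supset k$.
\end{cor}

\begin{proof}
Stably free modules of rank $r$ belong to $\V_r(X,0)$. A module which is stably free over $L$ is stably free over $k$, by specialization.
\end{proof}

Every projective module over the ring of Theorem \ref{infinite} is stably free. That ring therefore has exactly countably infinitely many finitely generated projective modules. With three variables in place of four, all of them would be free by \cite{Fasel11}.

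\begin{thm}\label{nomoduli}
Suppose that $k$ is uncountable. Let $T$ be a connected $k$-scheme of finite type and let $\E$ be a vector bundle on $X\times T$. If the bundles $\E_t$, for $t\in T(k)$, all have the same Chern classes, then they are all isomorphic.
\end{thm}

\begin{proof}
Any two points of $T(k)$ are joined by a chain of curves, so we may take $T$ to be a curve $C$. Let $r$ be the rank of $\E$ and let $c\in C_r(X)$ be the common value of the Chern classes of the fibres. Put $\delta_i=c_i(\E)-c_i\in CH^i(X\times C)$.

We first show that, after a finite cover of $C$, the classes $\delta_i$ vanish over every $O_t$. Choose a countable algebraically closed subfield $k_0\subset k$ over which $X$, $C$ and the $\delta_i$ have models, and denote by $C_0$ the model of $C$. A point of $C(k)$ outside $C_0(k_0)$ gives an embedding $k_0(C_0)\to k$, and the $\delta_i$ vanish after this extension of scalars. Chow groups inject under extensions of algebraically closed fields. So the $\delta_i$ already vanish over a finite extension of $k_0(C_0)$. Replacing $C$ by the corresponding finite cover, we may assume that they vanish over a dense open subset of $C$. Then $\delta_i$ is a sum of classes $z\times[x]$, with $z\in CH^{i-1}(X)$ and $x\in C(k)$. These classes vanish over $O_t$, because $\Pic O_t=0$.

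Thus $\E_{O_t}$ has Chern classes $c$. By Proposition \ref{lifts} for the map $k\to O_t$, it is extended from a bundle on $X$, which must be $\E_t$. Hence $\E_t\otimes_kK\simeq\E_K$ for every $t$. The right side does not depend on $t$, and Theorem \ref{basechange} concludes the proof.
\end{proof}

\subsection{Invariance under algebraic equivalence}

\begin{thm}\label{deformation}
Let $c,c'\in C_r(X)$, and suppose that $c_i$ is algebraically equivalent to $c_i'$ for every $i$. Then there is a bijection $\V_r(X,c)\simeq\V_r(X,c')$.
\end{thm}

\begin{proof}
It suffices to treat the case where $c=\gamma_s$ and $c'=\gamma_t$, for a curve $C$ and a class $\gamma\in C_r(X\times C)$. For a line bundle $N$, define $\gamma\otimes N$ by the usual formula for the Chern classes of a twisted bundle:
$$(\gamma\otimes N)_i=\sum_{j=0}^i\binom{r-j}{i-j}\gamma_j\,c_1(N)^{i-j},\qquad\gamma_0=1.$$
This is an action of the Picard group. By Lemma \ref{kummer}, after replacing $C$ by a finite \'etale cover and $s,t$ by points above them, we can choose $N$ on $X\times C$ such that $\gamma'=\gamma\otimes N^{-1}$ has constant determinant. We then have bijections
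$$\xymatrix@C=3.2em{\V_r(X,\gamma_s)\ar[r]^-{\otimes N_s^{-1}} & \V_r(X,\gamma'_s)\ar[r]^-{\tau_{\gamma'}} & \V_r(X,\gamma'_t)\ar[r]^-{\otimes N_t} & \V_r(X,\gamma_t),}$$
the middle one being given by Proposition \ref{transport}.
\end{proof}

\begin{cor}\label{existence}
Whether $c\in C_r(X)$ is the sequence of Chern classes of a bundle of rank $r$ depends only on $c$ modulo algebraic equivalence. In particular, this is the case whenever all the $c_i$ are algebraically trivial. Every algebraically trivial class in $CH^r(X)$ is the class of a smooth closed subscheme of codimension $r$.
\end{cor}

\begin{proof}
The first two assertions follow from Theorem \ref{deformation}, since $\V_r(X,0)$ contains the trivial bundle. For the last one, write the given class as $c_r(E)$ with $E$ of rank $r$. The bundle $E$ is globally generated, so a general section is transversal to the zero section. Its zero locus is the required subscheme.
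\end{proof}

For a bundle $E$ on $X$, let $\Sigma(E)$ be the set of isomorphism classes of bundles stably isomorphic to $E$.

\begin{cor}\label{cancel}
If $E$ and $E'$ are algebraically equivalent bundles on $X$, then $\Sigma(E)$ and $\Sigma(E')$ are in bijection. In particular, $E$ is cancellative if and only if $E'$ is. If the stably free modules of rank $r$ over $k[X]$ are free, then every bundle algebraically equivalent to $\O_X^r$ is cancellative.
\end{cor}

\begin{proof}
We may assume that $E=\E_s$ and $E'=\E_t$ for a bundle $\E$ of rank $r$ on $X\times C$. Two bundles are stably isomorphic exactly when they have the same class in $K_0(X)$. So tensoring with a line bundle $N$ identifies $\Sigma(E)$ with $\Sigma(E\otimes N)$. By Lemma \ref{kummer}, we may therefore assume that the Chern classes $\gamma$ of $\E$ have constant determinant.

Take $n>\dim X$. By Bass's cancellation theorem, $\Sigma(\E_s)$ is the fibre of the stabilization map
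$$\V_r(X,\gamma_s)\longrightarrow\V_{r+n}(X,(\gamma_s,0))$$
over $\E_s\oplus\O_X^n$, and likewise for $t$. Both parts of Proposition \ref{transport} now show that $\tau_\gamma$ maps $\Sigma(\E_s)$ bijectively onto $\Sigma(\E_t)$.
\end{proof}

\begin{cor}
Let $\E$ be a bundle of rank $r\geq 2$ on $X\times C$, such that $\det\E$ is pulled back from $X$ and $c_r(\E)=0$. If one fibre of $\E$ has a trivial direct summand of rank $1$, then every fibre has one.
\end{cor}

\begin{proof}
The Chern classes of $\E$ are of the form $(\gamma,0)$, with $\gamma\in C_{r-1}(X\times C)$. If $\E_s\simeq F\oplus\O_X$, then $\E_t\simeq\tau_\gamma(F)\oplus\O_X$ by Proposition \ref{transport}.
\end{proof}

\begin{rem}
Theorem A does not compute the sets $\V_r(X,c)$, and Section \ref{rows} shows that they can reflect Chow groups modulo $2$ of arbitrary threefolds. Our arguments say nothing about singular algebras or about positive characteristic. Smoothness is needed for the representability of vector bundles, and characteristic $0$ is used in Lemma \ref{stable} and in Theorem \ref{freudenthal}.
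\end{rem}

\begin{thebibliography}{99}

\bibitem{AD} A. Ananyevskiy and A. Druzhinin, \emph{Rigidity for linear framed presheaves and generalized motivic cohomology theories}, Adv. Math. \textbf{333} (2018), 423--462.

\bibitem{ABH} A. Asok, T. Bachmann and M. J. Hopkins, \emph{On $\P^1$-stabilization in unstable motivic homotopy theory}, arXiv:2306.04631.

\bibitem{AF} A. Asok and J. Fasel, \emph{A cohomological classification of vector bundles on smooth affine threefolds}, Duke Math. J. \textbf{163} (2014), 2561--2601.

\bibitem{AFH} A. Asok, J. Fasel and M. J. Hopkins, \emph{Localization and nilpotent spaces in $\A^1$-homotopy theory}, Compos. Math. \textbf{158} (2022), 654--720.

\bibitem{AHW1} A. Asok, M. Hoyois and M. Wendt, \emph{Affine representability results in $\A^1$-homotopy theory I: vector bundles}, Duke Math. J. \textbf{166} (2017), 1923--1953.

\bibitem{AHW2} A. Asok, M. Hoyois and M. Wendt, \emph{Affine representability results in $\A^1$-homotopy theory II: principal bundles and homogeneous spaces}, Geom. Topol. \textbf{22} (2018), 1181--1225.

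\bibitem{BFL} S. Banerjee, J. Fasel and S. Lerbet, \emph{Suslin's cancellation conjecture on smooth real affine varieties with few real points}, arXiv:2608.17890.

\bibitem{Bass} H. Bass, \emph{$K$-theory and stable algebra}, Publ. Math. IH\'ES \textbf{22} (1964), 5--60.

\bibitem{BO} S. Bloch and A. Ogus, \emph{Gersten's conjecture and the homology of schemes}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{7} (1974), 181--201.

\bibitem{Fasel11} J. Fasel, \emph{Stably free modules over smooth affine threefolds}, Duke Math. J. \textbf{156} (2011), 33--49.

\bibitem{Fasel21} J. Fasel, \emph{Suslin's cancellation conjecture in the smooth case}, arXiv:2111.13088.

\bibitem{FRS} J. Fasel, R. A. Rao and R. G. Swan, \emph{On stably free modules over affine algebras}, Publ. Math. IH\'ES \textbf{116} (2012), 223--243.

\bibitem{Gabber} O. Gabber, \emph{$K$-theory of Henselian local rings and Henselian pairs}, Contemp. Math. \textbf{126} (1992), 59--70.

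\bibitem{Mattis} K. Mattis, \emph{\'Etale rigidity for motivic spaces}, preprint, 2025.

\bibitem{MVW} C. Mazza, V. Voevodsky and C. Weibel, \emph{Lecture notes on motivic cohomology}, Clay Math. Monographs \textbf{2}, Amer. Math. Soc., 2006.

\bibitem{MK} N. Mohan Kumar, \emph{Stably free modules}, Amer. J. Math. \textbf{107} (1985), 1439--1444.

\bibitem{MKM} N. Mohan Kumar and M. P. Murthy, \emph{Algebraic cycles and vector bundles over affine three-folds}, Ann. of Math. (2) \textbf{116} (1982), 579--591.

\bibitem{MorelConn} F. Morel, \emph{The stable $\A^1$-connectivity theorems}, $K$-Theory \textbf{35} (2005), 1--68.

\bibitem{MorelFM} F. Morel, \emph{On the Friedlander--Milnor conjecture for groups of small rank}, Current Developments in Mathematics 2010, Int. Press, 2011, 45--93.

\bibitem{Morel} F. Morel, \emph{$\A^1$-algebraic topology over a field}, Lecture Notes in Math. \textbf{2052}, Springer, 2012.

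\bibitem{Murthy} M. P. Murthy, \emph{Zero cycles and projective modules}, Ann. of Math. (2) \textbf{140} (1994), 405--434.

\bibitem{OVV} D. Orlov, A. Vishik and V. Voevodsky, \emph{An exact sequence for $K^M_*/2$ with applications to quadratic forms}, Ann. of Math. (2) \textbf{165} (2007), 1--13.

\bibitem{RO} O. R\"ondigs and P. A. {\O}stv{\ae}r, \emph{Rigidity in motivic homotopy theory}, Math. Ann. \textbf{341} (2008), 651--675.

\bibitem{Schlichting} M. Schlichting, \emph{Euler class groups and the homology of elementary and general linear groups}, Adv. Math. \textbf{320} (2017), 1--81.

\bibitem{Suslin77} A. A. Suslin, \emph{A cancellation theorem for projective modules over algebras}, Dokl. Akad. Nauk SSSR \textbf{236} (1977), 808--811.

\bibitem{Suslin83} A. A. Suslin, \emph{On the $K$-theory of algebraically closed fields}, Invent. Math. \textbf{73} (1983), 241--245.

\bibitem{Syed} T. Syed, \emph{The cancellation of projective modules of rank $2$ with a trivial determinant}, Algebra Number Theory \textbf{15} (2021), 109--140.

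\bibitem{Totaro} B. Totaro, \emph{Complex varieties with infinite Chow groups modulo $2$}, Ann. of Math. (2) \textbf{183} (2016), 363--375.

\bibitem{Wendt} M. Wendt, \emph{Variations in $\A^1$ on a theme of Mohan Kumar}, Int. Math. Res. Not. (2021), no. 9, 6621--6655.

\bibitem{Williams} B. Williams, \emph{The motivic cohomology of Stiefel varieties}, J. $K$-Theory \textbf{10} (2012), 141--163.

\end{thebibliography}

\end{document}
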